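\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\n}{\mathfrak n}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\renewcommand{\qedsymbol}{$\diamond$}

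\title[Optimal Rates of Mixing]{Optimal Rates of Mixing for Nilmanifold Automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the optimal exponential rate of mixing, of every order, for an arbitrary ergodic automorphism of a compact nilmanifold and $\theta$-H\"older functions with $\theta\le 1/2$. It equals the rate on the maximal toral quotient and is given by an explicit formula in the eigenvalues. The threshold $1/2$ is sharp: for every $\theta>1/2$, computing the optimal rate is at least as hard as Hilbert's tenth problem over $\Q$. We also determine the optimal rate for smooth functions, in terms of rational coadjoint orbits. The main tool is an uncertainty principle for unitary representations of nilpotent groups.
\end{abstract}

\maketitle

\section{Introduction}

For a toral automorphism, Fourier analysis turns decay of correlations into a problem about lattice points. Lind \cite{Lind} proved exponential mixing in this way, and finer estimates for the lattice point problem appear in \cite{FW,FI}. On a nilmanifold, Parry \cite{Parry} showed that an automorphism is mixing exactly when its maximal toral quotient is. The quantitative theory came much later. Gorodnik and Spatzier \cite{GS} deduced exponential mixing of all orders from the equidistribution theorem of Green and Tao \cite{GT}, with an unspecified rate, and this was extended to commuting automorphisms in \cite{GS2,BV}. Recently Wang \cite{Wang} obtained rates which are explicit in the Lyapunov exponents, under regularity assumptions along (weak) stable and unstable directions only. To our knowledge, beyond tori the true rate has been identified only for Heisenberg nilmanifolds \cite{Faure,Forni,BK}. In this paper we study the true rate on general nilmanifolds, and we find the exact range of H\"older exponents in which Parry's theorem holds quantitatively.

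\subsection{Exponential mixing}
Let $X=G/\Lambda$ be a compact nilmanifold of dimension $d\ge 1$, where $G$ is a simply connected nilpotent Lie group of step $r$ with Lie algebra $\g$, and let $\mu$ be the Haar probability measure on $X$. We use a metric on $X$ coming from a right-invariant Riemannian metric on $G$. For an integer $k\ge 0$ and $k<\theta\le k+1$, the space $C^\theta(X)$ consists of complex-valued functions whose derivatives of order $k$ are $(\theta-k)$-H\"older. Given an automorphism $\beta$ of $X$, we set
$$
\cC_\theta(\beta)=\sup_{\|f_0\|_{C^\theta},\|f_1\|_{C^\theta}\le 1}
\left|\int_X f_0\,(f_1\circ\beta)\,d\mu-\int_X f_0\,d\mu\int_X f_1\,d\mu\right|.
$$
The {\em mixing exponent} of an automorphism $\alpha$ is the nondecreasing function
$$
\gamma(\theta)=\liminf_{n\to\infty}-\frac1n\log\cC_\theta(\alpha^n).
$$
Thus $e^{-\gamma(\theta)}$ is the infimum of the numbers $\rho$ for which $\cC_\theta(\alpha^n)=O(\rho^n)$. The main theorem of \cite{GS} says that $\gamma(\theta)>0$ when $\alpha$ is ergodic.

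We identify the maximal toral quotient $G/[G,G]\Lambda$ with $\R^l/\Z^l$ and write $\bar\beta\in\mathrm{GL}_l(\Z)$ for the matrix induced by $\beta$. For a polynomial $P$ with nonzero roots $\lambda_1,\ldots,\lambda_k$, let
$$
m(P)=\min_{t\in\R}\frac1k\sum_{i=1}^k\big|\log|\lambda_i|-t\big|.
$$
The minimum is attained at a median of the numbers $\log|\lambda_i|$. We denote by $m(\alpha)$ the least value of $m(P)$ over the $\Q$-irreducible factors $P$ of the characteristic polynomial of $\bar\alpha$. By the theorems of Parry and Kronecker, $m(\alpha)>0$ if and only if $\alpha$ is ergodic.

Our main result is the following.

\begin{Theorem}\label{th:main}
Let $\alpha$ be an ergodic automorphism of a compact nilmanifold $X$. Then for every $\theta\in(0,1/2)$ and $n\ge 1$,
$$
e^{-\theta m(\alpha)n}\ll\cC_\theta(\alpha^n)\ll n\,e^{-\theta m(\alpha)n}.
$$
For every $\theta>0$,
\begin{equation}\label{eq:bounds}
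\min\{\theta,1/2\}\,m(\alpha)\le\gamma(\theta)\le\theta\, m(\alpha).
\end{equation}
In particular, $\gamma(\theta)=\theta\,m(\alpha)$ for all $\theta\le 1/2$.
\end{Theorem}

The factor $n$ cannot be removed in general (Remark \ref{r:log}), and for every $\theta$ each of the bounds in \eqref{eq:bounds} is attained (Proposition \ref{p:example}). We derive Theorem \ref{th:main} from an estimate which is uniform over the whole automorphism group, and hence applies to any group of automorphisms, commutative or not. Let
$$
M(\beta)=\min_{v\in\Z^l\setminus\{0\}}\|v\|\,\|{}^t\bar\beta v\|.
$$

\begin{Theorem}\label{th:uniform}
Let $X$ be a compact nilmanifold and $\theta\in(0,1/2)$. Then for every automorphism $\beta$ of $X$,
$$
M(\beta)^{-\theta}\ll\cC_\theta(\beta)\ll M(\beta)^{-\theta}\log(2M(\beta)),
$$
with implied constants independent of $\beta$.
\end{Theorem}

These theorems are proved in Section \ref{sec:mix}, without the use of equidistribution. The geometry of numbers gives an inequality of Heisenberg type, namely $\|\nabla f\|_{L^2}\|\nabla(f\circ\beta)\|_{L^2}\gg M(\beta)\|f\|_{L^2}^2$ for $f$ with zero integral. In Section \ref{sec:unc} we show that in any unitary representation of a nilpotent group, an inequality of this type forces decay of inner products with every exponent less than $1/2$. This is done by a positive commutator argument and induction on scales.

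In Section \ref{sec:multiple} we show that the optimal exponent does not depend on the order of mixing, whatever the regularity.

\begin{Theorem}\label{th:multiple}
Let $\alpha$ be an ergodic automorphism of a compact nilmanifold $X$, and let $\theta>0$, $0<\gamma<\gamma(\theta)$ and $s\ge 1$. Then for all $f_0,\ldots,f_s\in C^\theta(X)$ and $n_0,\ldots,n_s\in\Z$,
$$
\int_X\prod_{i=0}^s(f_i\circ\alpha^{n_i})\,d\mu=\prod_{i=0}^s\int_X f_i\,d\mu
+O\left(e^{-\gamma\min_{i\ne j}|n_i-n_j|}\prod_{i=0}^s\|f_i\|_{C^\theta}\right).
$$
The estimate fails for every $s\ge 1$ and $\gamma>\gamma(\theta)$.
\end{Theorem}

That the rates of \cite{Wang} pass to all orders without loss was shown there. As in that paper, we split the product into two blocks. A smoothing operator then allows us to use an arbitrary two-point estimate as the input.

\subsection{Smooth functions}
Let $\g=\bigoplus_\chi\g_\chi$, where $\g_\chi$ is the sum of the real generalised eigenspaces of $D\alpha$ with eigenvalues of modulus $e^\chi$. For $\ell\in\g^*$, we set
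$$
h(\ell)=\sum_{\chi>0}\chi\cdot\rk\left(\ell([\cdot,\cdot])|_{\g_\chi\times\g_{-\chi}}\right).
$$
When $\ell$ is periodic under $D\alpha$, this is the sum of the positive Lyapunov exponents on the tangent space at $\ell$ to its coadjoint orbit. Let $h_*(\alpha)$ be the minimum of $h(\ell)$ over all nonzero periodic $\ell$ which are rational with respect to $\Lambda$. Such $\ell$ exist exactly when some eigenvalue of $D\alpha$ is a root of unity.

\begin{Theorem}\label{th:smooth}
Let $\alpha$ be an ergodic automorphism of a compact nilmanifold $X$.
\begin{enumerate}
\item[(i)] If some eigenvalue of $D\alpha$ is a root of unity, then $\gamma(\theta)=h_*(\alpha)/2$ for all sufficiently large $\theta$. More precisely, for such $\theta$ there is $c>0$ such that for $n\ge 1$,
$$
n^{-c}e^{-h_*(\alpha)n/2}\ll\cC_\theta(\alpha^n)\ll n^{c}e^{-h_*(\alpha)n/2}.
$$
\item[(ii)] Otherwise, $\gamma(\theta)\to\infty$ as $\theta\to\infty$.
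\end{enumerate}
\end{Theorem}

Part (ii) is due to Wang \cite{Wang}, and we include it because it comes out of the same argument. For the three-dimensional Heisenberg group, part (i) recovers the modulus of the leading resonances found in \cite{Faure,Forni,BK}. The proof, given in Section \ref{sec:smooth}, uses the orbit method with control of heights.

\subsection{The threshold $1/2$}
One would like to have a formula for $\gamma(\theta)$ in terms of eigenvalues on the whole H\"older range $0<\theta\le 1$. The Heisenberg case already shows that $\theta\,m(\alpha)$ is not the answer when $\theta>1/2$. In Section \ref{sec:threshold} we show that there is no such formula, because beyond $1/2$ the exponent detects rational points on arbitrary varieties. Let $\chi_0=\log\frac{3+\sqrt5}{2}$.

\begin{Theorem}\label{th:threshold}
There is an algorithm which, given $P\in\Z[x_1,\ldots,x_p]$, constructs an ergodic automorphism $\alpha$ of a nilmanifold of step at most two such that $m(\alpha)=\chi_0$ and, for every $\theta>1/2$,
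\begin{enumerate}
\item[(i)] $\gamma(\theta)=\chi_0/2$ if $P$ has a zero in $\Q^p$,
\item[(ii)] $\gamma(\theta)\ge\min\{\theta,1\}\chi_0$ otherwise.
\end{enumerate}
\end{Theorem}

According to the recent preprint \cite{H10}, no algorithm decides whether an integer polynomial has a rational zero. Granting that result, for each fixed $\theta>1/2$ no algorithm computes $\gamma(\theta)$ to a prescribed accuracy. Nothing else in this paper depends on \cite{H10}.

\subsection{Further remarks}
\begin{itemize}
\item Theorems \ref{th:main} and \ref{th:uniform} also hold for {\em affine maps} $x\mapsto g_0\beta(x)$, uniformly in $g_0\in G$ (see Remark \ref{r:affine}).
\item For {\em intermediate regularity}, when $\theta$ exceeds $1/2$ but is not large, we do not determine $\gamma(\theta)$ in general. We have the bounds \eqref{eq:bounds}, the bound $\gamma(\theta)\le h_*(\alpha)/2$, and the exact value for the family in Section \ref{sec:threshold}. Theorem \ref{th:threshold} leaves room for a description by a minimum over rational points, as in Theorem \ref{th:smooth}.
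\end{itemize}

\section{An uncertainty principle}\label{sec:unc}

Let $\n$ be the free nilpotent Lie algebra of step $r$ with generators $U_1,\ldots,U_d$, $V_1,\ldots,V_d$, and let $N$ be the corresponding simply connected group. For a smooth vector $f$ in a unitary representation of $N$, we write
$$
|f|_U=\sum_{i=1}^d\|U_if\|\quad\hbox{and}\quad |f|_V=\sum_{i=1}^d\|V_if\|.
$$

\begin{Theorem}\label{th:unc}
Let $\kappa\in(0,1/2)$ and $M>0$. Suppose that a unitary representation of $N$ satisfies
\begin{equation}\label{eq:heis}
|f|_U\,|f|_V\ge M\|f\|^2\quad\hbox{for all smooth vectors $f$.}
\end{equation}
Then for all smooth vectors $f$ and $g$,
$$
|\langle f,g\rangle|\ll M^{-\kappa}(\|f\|+|f|_U)(\|g\|+|g|_V),
$$
where the implied constant depends only on $d$, $r$ and $\kappa$.
\end{Theorem}

This can be viewed as a noncommutative analogue of the estimates of Phong and Stein \cite{PS} for oscillatory integral operators. It follows by iterating the next statement.

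\begin{Proposition}\label{p:split}
There is $C=C(d,r)$, and for every $R\ge 1$ there is $L=L(d,r,R)$, with the following property. If a unitary representation of $N$ satisfies
\begin{equation}\label{eq:gap}
|f|_U+|f|_V\ge L\|f\|\quad\hbox{for all smooth vectors $f$,}
\end{equation}
then there are symmetric operators $T_U,T_V$ on the space of smooth vectors such that $T_U+T_V=I$ and
\begin{align*}
\|T_Uf\|+R^{-1}|T_Uf|_U&\le CR^{-1/2}(\|f\|+|f|_U),\\
\|T_Vf\|+R^{-1}|T_Vf|_V&\le CR^{-1/2}(\|f\|+|f|_V).
\end{align*}
\end{Proposition}

\begin{proof}[Proof of Theorem \ref{th:unc}]
Let $\Phi(M)\le 1$ be the least number such that
$$
|\langle f,g\rangle|\le\Phi(M)(\|f\|+|f|_U)(\|g\|+|g|_V)
$$
in all representations satisfying \eqref{eq:heis}. We fix $R>1$ with $2CR^{-1/2}\le R^{-\kappa}$ and take $L$ from Proposition \ref{p:split}. If $M\ge L^2$, then \eqref{eq:heis} implies \eqref{eq:gap}, and we can write
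$$
\langle f,g\rangle=\langle T_Uf,g\rangle+\langle f,T_Vg\rangle.
$$
Composing the representation with the automorphism $U_i\mapsto R^{-1}U_i$, $V_i\mapsto V_i$, we obtain a representation which satisfies \eqref{eq:heis} with $M/R$ in place of $M$. Hence,
\begin{align*}
|\langle T_Uf,g\rangle|&\le\Phi(M/R)\left(\|T_Uf\|+R^{-1}|T_Uf|_U\right)(\|g\|+|g|_V)\\
&\le CR^{-1/2}\Phi(M/R)(\|f\|+|f|_U)(\|g\|+|g|_V).
\end{align*}
The second term is treated symmetrically, so $\Phi(M)\le R^{-\kappa}\Phi(M/R)$ for $M\ge L^2$. The bound $\Phi(M)\le(L^2/M)^\kappa$ is trivial for $M\le L^2$, and it now follows for all $M$ by induction.
\end{proof}

\subsection{Invariant pseudodifferential operators}
We recall the standard facts that are needed (see \cite{Str} and \cite[\S18.1]{Hor}). Let $\Psi^j$ be the space of properly supported classical pseudodifferential operators of order $j$ on $N$ which commute with left translations. The principal symbol $\sigma(P)$ of $P\in\Psi^j$ is a smooth function on $\n^*\setminus\{0\}$, positively homogeneous of degree $j$, and it vanishes exactly when $P\in\Psi^{j-1}$. Every such function $a$ is the principal symbol of some operator $\Op(a)\in\Psi^j$. We have $\sigma(PP')=\sigma(P)\sigma(P')$ and $\sigma(P^*)=\overline{\sigma(P)}$. An element $Z\in\n$ belongs to $\Psi^1$ and has symbol $\sqrt{-1}\,\xi(Z)$. For $P\in\Psi^j$, we have $[Z,P]\in\Psi^j$ and
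$$
\sigma([Z,P])=H_Z\sigma(P),\quad\hbox{where}\quad H_Za(\xi)=\frac{d}{ds}\Big|_{s=0}a(\xi\circ e^{s\ad Z}).
$$

Every $P\in\Psi^j$ is a convolution with a compactly supported distribution. It therefore acts on the smooth vectors of any unitary representation of $N$, compatibly with products and adjoints. When $j<0$, the distribution is an integrable function, so $P$ is bounded uniformly in the representation. The same holds for $P\in\Psi^0$. Indeed, if $c>\sup|\sigma(P)|^2$ and $P'=\Op((c-|\sigma(P)|^2)^{1/2})$, then $P^*P+P'^*P'-c\in\Psi^{-1}$.

We write $o(1)$ for a quantity which tends to zero as $L\to\infty$, uniformly over the representations satisfying \eqref{eq:gap}. It may depend on the operators involved.

\begin{Lemma}\label{l:calc}
In a representation satisfying \eqref{eq:gap},
\begin{enumerate}
\item[(i)] $\|P\|=o(1)$ for $P\in\Psi^{-1}$,
\item[(ii)] $\re\langle Pf,f\rangle\ge-o(1)\|f\|^2$ for $P\in\Psi^0$ with $\sigma(P)\ge 0$,
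\item[(iii)] $\|P\|\le\sup|\sigma(P)|+o(1)$ for $P\in\Psi^0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
In (i), the operators $U_iP$ and $V_iP$ belong to $\Psi^0$, so that
$$
L\|Pf\|\le|Pf|_U+|Pf|_V\ll_P\|f\|.
$$
In (ii), we take $\eta>0$ and $P'=\Op((\sigma(P)+\eta)^{1/2})$. Then $P+\eta-P'^*P'\in\Psi^{-1}$, and (i) gives $\re\langle Pf,f\rangle\ge-(\eta+o(1))\|f\|^2$. Since $\eta$ is arbitrary, (ii) follows. For (iii), we apply (ii) to $\sup|\sigma(P)|^2-P^*P$.
\end{proof}

\subsection{Proof of Proposition \ref{p:split}}
In this proof the implied constants depend only on $d$ and $r$, while $o(1)$ may also depend on $R$. For a word $w=E_1\cdots E_j$ in the generators, with $1\le j\le r$, we define functions on $\n^*\setminus\{0\}$ by
$$
p_w(\xi)=R^{-j}\xi([E_1,[E_2,\ldots,[E_{j-1},E_j]\ldots]]),\qquad
u_w=p_w\Big(\sum_{w'}p_{w'}^2\Big)^{-1/2}.
$$
The brackets span $\n$, so $u_w$ is smooth and homogeneous of degree zero, and $\sum_wu_w^2=1$. We set $p_w=u_w=0$ for longer words. For a generator $E$, we have $H_Ep_w=Rp_{Ew}$, and hence
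\begin{equation}\label{eq:der}
|H_Eu_w|=R\,\Big|u_{Ew}-u_w\sum_{w'}u_{w'}u_{Ew'}\Big|\le 2R.
\end{equation}
Let $\mathcal W$ be the set of words whose first letter is one of the $U_i$, and let $t=\sum_{w\in\mathcal W}u_w^2$. We take for $T_U$ a symmetric element of $\Psi^0$ with symbol $t$, and put $T_V=I-T_U$. The symbol of $T_V$ is the analogous sum over the words starting with one of the $V_i$, so it suffices to estimate $T_U$.

We claim that for every $w\in\mathcal W$,
\begin{equation}\label{eq:claim}
|\langle\Op(u_w^2)f,f\rangle|\ll(R^{-1}+o(1))(\|f\|+|f|_U)^2.
\end{equation}
If $w=U_i$, then $u_w^2$ is the product of $\xi(U_i)$ and a symbol of degree $-1$. Hence $\Op(u_w^2)=PU_i+P'$ with $P,P'\in\Psi^{-1}$, and \eqref{eq:claim} follows from Lemma \ref{l:calc}(i).

Now let $w=U_iw'$ with $w'$ nonempty. For $\xi\ne 0$, we put $\xi_s=\xi\circ e^{s\ad U_i}$. Then $q(s)=p_{w'}(\xi_s)$ is a polynomial of degree less than $r$, and $q'(s)=Rp_w(\xi_s)$. If $q$ is constant, then $u_w(\xi_s)=0$ for all $s$. Otherwise, let $z_j$ be the real parts of the roots of $q$. We have
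$$
u_w(\xi_s)^2\le\min\left\{1,\frac{q'(s)^2}{R^2q(s)^2}\right\}
\le\sum_j\min\left\{1,\frac{r^2}{R^2(s-z_j)^2}\right\}.
$$
In both cases $\int_\R u_w(\xi_s)^2\,ds\le 4r^2/R$. Therefore, the symbols of degree zero
$$
b(\xi)=-\int_0^1(1-s)u_w(\xi_s)^2\,ds\quad\hbox{and}\quad c(\xi)=\int_0^1u_w(\xi_s)^2\,ds
$$
are bounded in absolute value by $4r^2/R$. Integration by parts gives $u_w^2=H_{U_i}b+c$, so that
$$
\Op(u_w^2)-[U_i,\Op(b)]-\Op(c)\in\Psi^{-1}.
$$
Since $U_i$ is skew-symmetric,
$$
|\langle[U_i,\Op(b)]f,f\rangle|\le 2\|\Op(b)\|\,\|f\|\,\|U_if\|.
$$
Now \eqref{eq:claim} follows from parts (i) and (iii) of Lemma \ref{l:calc}.

By \eqref{eq:der}, $|H_{U_i}t|\le 4R\sum_{w\in\mathcal W}|u_w|\ll R\,t^{1/2}$. As $0\le t\le 1$, this gives
$$
t^2+R^{-2}\sum_i(H_{U_i}t)^2\ll t.
$$
Using Lemma \ref{l:calc}(ii) and then \eqref{eq:claim}, we obtain
\begin{align*}
\|T_Uf\|^2+R^{-2}\sum_i\|[U_i,T_U]f\|^2&\ll|\langle T_Uf,f\rangle|+o(1)\|f\|^2\\
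&\ll(R^{-1}+o(1))(\|f\|+|f|_U)^2.
\end{align*}
Finally, $\|U_iT_Uf\|\le\|[U_i,T_U]f\|+(1+o(1))\|U_if\|$ by Lemma \ref{l:calc}(iii). The proposition follows once $L$ is so large that all the terms $o(1)$ are at most $R^{-1}$. \qed

\subsection{Application to nilmanifolds}
The group $G$ acts on $L^2(X)$ by $(gf)(x)=f(g^{-1}x)$. For $Z\in\g$ and an automorphism $\beta$ of $X$,
\begin{equation}\label{eq:chain}
Z(f\circ\beta)=(D\beta(Z)f)\circ\beta.
\end{equation}
We fix a rational basis $e_1,\ldots,e_d$ of $\g$, write $\|\cdot\|$ for the $L^2$-norm, and use the Sobolev norms
$$
\|f\|_k^2=\sum_{j=0}^k\sum_{i_1,\ldots,i_j}\|e_{i_1}\cdots e_{i_j}f\|^2.
$$
Their squares are additive over orthogonal $G$-invariant decompositions. The image of $Z\in\g$ in $\g/[\g,\g]=\R^l$ is denoted by $\bar Z$.

The next lemma says that a spectral gap on the torus lifts to $X$. Comparisons of this kind are known for finite nilpotent groups, for the diameter \cite{BT} and for the relaxation time \cite{HH}. We use the familiar argument with commutators.

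\begin{Lemma}\label{l:poincare}
Let $Z_1,\ldots,Z_p$ span $\g$, and suppose that $\max_i|\langle v,\bar Z_i\rangle|\ge\delta>0$ for all $v\in\Z^l\setminus\{0\}$. Then every $f\in C^\infty(X)$ with zero integral satisfies
$$
\delta\|f\|\ll\max_i\|Z_if\|,
$$
where the implied constant depends only on $X$.
\end{Lemma}

\begin{proof}
We may assume that $\delta=1$. Let $\eta=\max_i\|Z_if\|$, and let $K$ be the convex hull of the vectors $\pm Z_i$. Then $\|Zf\|\le\eta$ for $Z\in K$. By hypothesis, the first minimum of the polar body of $\bar K\subset\R^l$ is at least one. By Mahler's transference theorem \cite[Ch.~VIII]{Cas}, the last minimum of $\bar K$ is at most $l!$. Hence there are $W_1,\ldots,W_l\in l!\,K$ whose images are linearly independent vectors in $\Z^l$.

Let $G=G_1\supset G_2\supset\cdots$ be the lower central series. For $I=(i_1,\ldots,i_j)$ with $j\le r$ and for $t\in[0,1]$, we consider the group commutator
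$$
c_I(t)=[\exp(tW_{i_1}),[\exp W_{i_2},\ldots,[\exp W_{i_{j-1}},\exp W_{i_j}]\ldots]]\in G_j.
$$
It is a product of boundedly many elements of $\exp(l!\,K)$, so
\begin{equation}\label{eq:comm}
\|c_I(t)f-f\|\ll\eta.
\end{equation}
Modulo $G_{j+1}$, a commutator of length $j$ is a multilinear function of the images of its entries in $G/G_2$. Therefore the maps $c_I$ project to closed one-parameter subgroups of period one in the torus $\mathbb T_j=G_j/(G_j\cap\Lambda)G_{j+1}$, and these subgroups generate $\mathbb T_j$.

The space of functions with zero integral is the orthogonal sum of the $G$-invariant subspaces on which, for some $j\le r$, the group $G_j$ acts by a given nontrivial character of $\mathbb T_j$. On each of these subspaces some $c_I(t)$ acts as the scalar $e^{2\pi ikt}$ with $k\in\Z\setminus\{0\}$. Hence,
$$
\sum_I\int_0^1\|c_I(t)f-f\|^2\,dt\ge 2\|f\|^2,
$$
and the lemma follows from \eqref{eq:comm}.
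\end{proof}

\begin{Corollary}\label{c:key}
Let $\kappa\in(0,1/2)$. For every automorphism $\beta$ of $X$, all $A,B\ge 1$, and all $f,g\in C^\infty(X)$ with zero integral,
$$
|\langle f,g\circ\beta\rangle|\ll_{X,\kappa}\left(\frac{AB}{M(\beta)}\right)^{\kappa}
\left(\|f\|+A^{-1}\|f\|_1\right)\left(\|g\|+B^{-1}\|g\|_1\right).
$$
\end{Corollary}

\begin{proof}
The assignment $U_i\mapsto A^{-1}e_i$, $V_i\mapsto B^{-1}D\beta^{-1}(e_i)$ defines a surjective homomorphism $N\to G$, and so a representation of $N$ on the functions with zero integral. Let $M=M(\beta)/(AB)$. For $v\in\Z^l\setminus\{0\}$,
$$
\max_i|\langle v,\bar U_i\rangle|\cdot\max_i|\langle v,\bar V_i\rangle|
\gg(AB)^{-1}\|v\|\,\|{}^t\bar\beta^{-1}v\|\ge M.
$$
Thus for every $t>0$, Lemma \ref{l:poincare} applies to the vectors $tU_i$, $t^{-1}V_i$ with $\delta\gg M^{1/2}$. It gives $t|\phi|_U+t^{-1}|\phi|_V\gg M^{1/2}\|\phi\|$ for all smooth vectors $\phi$. Minimising over $t$, we get $|\phi|_U|\phi|_V\gg M\|\phi\|^2$. It remains to apply Theorem \ref{th:unc} and to note that $|g\circ\beta|_V\ll B^{-1}\|g\|_1$ by \eqref{eq:chain}.
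\end{proof}

\section{Mixing}\label{sec:mix}

This section contains the proofs of Theorems \ref{th:uniform} and \ref{th:main}. We use the Littlewood--Paley decomposition in the following form. For every $\theta>0$, a function $f\in C^\theta(X)$ with zero integral can be written as
\begin{equation}\label{eq:LP}
f=\sum_{A\in\{1,2,4,\ldots\}}f_A,\qquad
\|f_A\|_{C^j}\ll_{j,\theta}A^{j-\theta}\|f\|_{C^\theta}\quad\hbox{for all real $j\ge 0$,}
\end{equation}
where the $f_A$ are smooth and have zero integral. To obtain it, one applies the Euclidean decomposition in charts and subtracts from each piece its integral.

\subsection{Proof of Theorem \ref{th:uniform}}
Let $\mathbf e_v$ denote the character $e^{2\pi i\langle v,\cdot\rangle}$ of the torus, lifted to $X$. For $v\ne 0$, we have $\|\mathbf e_v\|_{C^\theta}\ll\|v\|^\theta$, and $\mathbf e_v\circ\beta=\mathbf e_{{}^t\bar\beta v}$. Taking $f_1=\mathbf e_v$ and $f_0=\overline{\mathbf e_v\circ\beta}$, we see that
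\begin{equation}\label{eq:lower}
\cC_\theta(\beta)\gg M(\beta)^{-\theta}\quad\hbox{for every $\theta>0$.}
\end{equation}

For the upper bound, we fix $\kappa\in(\theta,1/2)$ and write $M=M(\beta)$. It suffices to consider $f$ and $g$ with zero integrals and with $C^\theta$-norms at most one. By \eqref{eq:LP}, Corollary \ref{c:key} and the Cauchy--Schwarz inequality,
$$
|\langle f_A,g_B\circ\beta\rangle|\ll(AB)^{-\theta}\min\{1,(AB/M)^\kappa\}.
$$
There are $j+1$ pairs $(A,B)$ with $AB=2^j$. Hence,
\begin{equation}\label{eq:sum}
|\langle f,g\circ\beta\rangle|\ll\sum_{j\ge 0}(j+1)2^{-j\theta}\min\{1,(2^j/M)^\kappa\}.
\end{equation}
As $\kappa>\theta$, this sum is $O(M^{-\theta}\log(2M))$. \qed

\subsection{Proof of Theorem \ref{th:main}}
It remains to compute $M(\alpha^n)$. The method, which combines the norm form with Minkowski's theorem, is classical. Related minimisation problems are treated in \cite{FW,FI}.

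\begin{Lemma}\label{l:dioph}
Let $\tau\in\mathrm{GL}_p(\Z)$, and let $m$ be the least value of $m(P)$ over the irreducible factors $P$ of its characteristic polynomial. Then for $n\ge 1$,
$$
e^{mn}\ll_\tau\min_{v\in\Z^p\setminus\{0\}}\|v\|\,\|\tau^nv\|\ll_\tau e^{mn}.
$$
\end{Lemma}

\begin{proof}
Suppose first that the characteristic polynomial is irreducible. We identify $\Q^p$ with a number field $\Q(\lambda)$, so that $\tau$ is multiplication by the unit $\lambda$. Let $v_1,\ldots,v_p$ be the images of $v$ under the complex embeddings, and let $\chi_i=\log|\lambda_i|$. Given $a,b>0$, we define $t$ by $e^{nt}=b/a$. Since $\sum_i\chi_i=0$,
\begin{equation}\label{eq:box}
\prod_{i=1}^p\min\{a,be^{-n\chi_i}\}=(ab)^{p/2}\exp\Big(-\frac n2\sum_{i=1}^p|\chi_i-t|\Big).
\end{equation}
For $v\in\Z^p\setminus\{0\}$, the product $\prod_iv_i$ is a nonzero rational number with bounded denominator. With $a=\|v\|$ and $b=\|\tau^nv\|$, we have $|v_i|\ll\min\{a,be^{-n\chi_i}\}$. So \eqref{eq:box} is bounded below, and $ab\gg e^{mn}$.

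Conversely, we choose $a$ and $b$ so that $ab=e^{mn}$ and $t$ is a median of the $\chi_i$. Then \eqref{eq:box} equals one. By Minkowski's theorem, there is $v\in\Z^p\setminus\{0\}$ with $|v_i|\ll\min\{a,be^{-n\chi_i}\}$ for all $i$. It satisfies $\|v\|\,\|\tau^nv\|\ll ab$.

In general, we fix a composition series of the $\tau$-module $\Q^p$. A nonzero $v\in\Z^p$ determines a nonzero lattice vector in one of the composition factors, which gives the lower bound. For the upper bound, we use an irreducible submodule of $\ker P(\tau)$, where $m(P)=m$.
\end{proof}

Applying the lemma to ${}^t\bar\alpha$, we get $M(\alpha^n)\asymp e^{m(\alpha)n}$. The first claim of Theorem \ref{th:main} now follows from Theorem \ref{th:uniform}. The lower bound in \eqref{eq:bounds} follows from it because $\gamma$ is nondecreasing, and the upper bound follows from \eqref{eq:lower}. \qed

\begin{Remark}\label{r:log}
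{\em
Let $\alpha=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ act on $\R^2/\Z^2$, so that $m(\alpha)=\chi_0$, and let $v\in\Z^2\setminus\{0\}$. Since $\|\alpha^jv\|\asymp e^{\chi_0|j|}$, the lacunary series $f=\sum_{j\in\Z}e^{-\theta\chi_0|j|}\mathbf e_{\alpha^jv}$ is $\theta$-H\"older for $\theta<1$. It satisfies $\langle f,f\circ\alpha^n\rangle\ge(n+1)e^{-\theta\chi_0n}$. So the upper bounds in Theorems \ref{th:main} and \ref{th:uniform} are attained up to a constant.
}
\end{Remark}

\begin{Remark}\label{r:affine}
{\em
For an affine map $x\mapsto g_0\beta(x)$, formula \eqref{eq:chain} holds with $\Ad(g_0)D\beta$ in place of $D\beta$. Since $\Ad(g_0)$ acts trivially on $\g/[\g,\g]$, the proofs of Corollary \ref{c:key} and Theorem \ref{th:uniform} apply without change.
}
\end{Remark}

\section{Multiple mixing}\label{sec:multiple}

We now prove Theorem \ref{th:multiple}. Its last claim is seen by taking $f_2=\cdots=f_s=1$.

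For the estimate, we may assume that $n_0<\cdots<n_s$ and $\|f_i\|_{C^\theta}\le 1$. Writing each $f_i$ as a constant plus a function with zero integral and expanding the product, we may also assume that all $f_i$ have zero integral. Let $n_*=\min_{i\ne j}|n_i-n_j|$. We fix $\gamma'\in(\gamma,\gamma(\theta))$ and $\epsilon>0$ such that $\gamma''=\gamma'-\theta\epsilon>\gamma$.

We decompose each $f_i$ as in \eqref{eq:LP} and consider one of the resulting terms,
$$
\mathcal I=\int_X\prod_{i=0}^s(g_i\circ\alpha^{n_i})\,d\mu,\qquad g_i=(f_i)_{A_i}.
$$
Let $A=\max_iA_i$. Clearly, $|\mathcal I|\ll A^{-\theta}$. It suffices to show that
\begin{equation}\label{eq:I}
|\mathcal I|\ll e^{-\gamma''n_*},
\end{equation}
because then the sum of all the terms is bounded by a constant times
$$
\sum_{j\ge 0}(j+1)^s\min\{2^{-j\theta},e^{-\gamma''n_*}\}\ll n_*^{s+1}e^{-\gamma''n_*}\ll e^{-\gamma n_*}.
$$

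Since $\cC_\theta(\alpha^{-n})=\cC_\theta(\alpha^n)$, we are free to replace $\alpha$ by $\alpha^{-1}$ and to reverse the order of the functions. So we may assume that $A=A_i$ for some $i\ge 1$. We put $n=n_1-n_0\ge n_*$ and write
$$
\mathcal I=\int_XuF\,d\mu,\qquad u=g_0\circ\alpha^{-n},\qquad F=\prod_{i=1}^s(g_i\circ\alpha^{n_i-n_1}).
$$
Let $Z_1,\ldots,Z_p$ be a basis of $\bigoplus_{\chi\ge 0}\g_\chi$, and $Z_{p+1},\ldots,Z_d$ a basis of $\bigoplus_{\chi<0}\g_\chi$. By \eqref{eq:chain} and \eqref{eq:LP}, for every integer $J\ge 0$,
\begin{equation}\label{eq:partial}
\|Z_i^Ju\|_{C^0}\ll(n^dA)^J\quad(i\le p),\qquad \|Z_i^JF\|_{C^0}\ll A^{J-\theta}\quad(i>p).
\end{equation}

We fix $J>\gamma'/\epsilon$ and an even function $\psi\in C_c^\infty(\R)$ with integral one whose moments of orders $1,\ldots,J-1$ vanish. We take its support so small that $(t_1,\ldots,t_d)\mapsto\exp(t_dZ_d)\cdots\exp(t_1Z_1)$ is a chart on a cube containing $(\operatorname{supp}\psi)^d$. Let $B=e^{\epsilon n}A$ and
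$$
S_i\phi(x)=\int_\R\psi(t)\,\phi(\exp(tZ_i/B)x)\,dt.
$$
These operators are symmetric and uniformly bounded on $C^0(X)$. By Taylor's formula, $\|\phi-S_i\phi\|_{C^0}\ll B^{-J}\|Z_i^J\phi\|_{C^0}$. We have
$$
I-S_p\cdots S_1=\sum_{i\le p}S_p\cdots S_{i+1}(I-S_i),
$$
and a similar identity holds for $S_{p+1}\cdots S_d$. Hence, with $S=S_1\cdots S_d$, it follows from \eqref{eq:partial} that
\begin{align*}
\mathcal I&=\int_X(S_p\cdots S_1u)(S_{p+1}\cdots S_dF)\,d\mu+O\left((n^de^{-\epsilon n})^J\right)\\
&=\int_Xg_0\cdot((SF)\circ\alpha^n)\,d\mu+O(e^{-\gamma'n}).
\end{align*}
The operator $S$ is a convolution with a smooth function on $G$ whose derivatives of order $j$ have $L^1$-norm $O(B^j)$. Therefore,
$$
\|SF\|_{C^\theta}\ll B^\theta\|F\|_{C^0}\ll e^{\theta\epsilon n}.
$$
The function $g_0$ has zero integral and $\|g_0\|_{C^\theta}\ll 1$. So the last integral is $O(\cC_\theta(\alpha^n)e^{\theta\epsilon n})=O(e^{-\gamma''n})$. This proves \eqref{eq:I} and the theorem. \qed

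\section{Mixing for smooth functions}\label{sec:smooth}

In this section we prove Theorem \ref{th:smooth}. Passing from $\alpha$ to $\alpha^p$ multiplies $h_*$ by $p$, and $\cC_\theta(\alpha^{n+1})\asymp\cC_\theta(\alpha^n)$. So we may assume that no root of unity other than $1$ is an eigenvalue of $D\alpha$.

The semisimple part $\alpha_s$ of $D\alpha$ is a rational automorphism of $\g$. We call a functional on a $D\alpha$-invariant subspace of $\g$ {\em neutral} if it is fixed by $\alpha_s$. A neutral functional on $\g$ vanishes on $\g_\chi$ for $\chi\ne 0$. Let $a$ denote the automorphism of $\g$, and of $G$, which acts on $\g_\chi$ as $e^\chi$. Then
\begin{equation}\label{eq:poly}
\|(D\alpha^na^{-n})^{\pm 1}\|\ll n^d\quad\hbox{for $n\ge 1$.}
\end{equation}

We observe that
\begin{equation}\label{eq:hmin}
h(\ell)\ge h_*(\alpha)\quad\hbox{for every nonzero neutral rational $\ell\in\g^*$.}
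\end{equation}
Indeed, $\ell\circ D\alpha^j$ is a polynomial in $j$, and its leading coefficient $\ell_0$ is a nonzero rational functional fixed by $D\alpha$. The function $h$ is invariant under $D\alpha$ and under scaling, and it is lower semicontinuous. Hence $h(\ell_0)\le h(\ell)$.

We fix a number field $\mathbb K\subset\R$ over which all the spaces $\g_\chi$ are defined. The {\em height} of a vector or functional over $\mathbb K$ is the largest multiplicative Weil height of its coordinates in a fixed rational basis. Let $Q\ge 2$. A bounded number of field operations on numbers of height at most $Q$ produces numbers of height at most $Q^{O(1)}$, and a nonzero $x\in\mathbb K$ of height at most $Q$ satisfies $Q^{-O(1)}\le|x|\le Q^{O(1)}$ (see \cite[\S1.5]{BG}). In this section the constants $O(1)$ depend only on $X$ and $\alpha$.

\subsection{The spectrum of $X$}
We refer to \cite{CG} for the orbit method. We write $\pi_O$ or $\pi_\ell$ for the irreducible representation attached to the coadjoint orbit $O$ of $\ell\in\g^*$, and $\cH_O\subset L^2(X)$ for the corresponding isotypic component. The first two parts of the following lemma go back to Moore \cite{Moore}.

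\begin{Lemma}\label{l:spectrum}
\begin{enumerate}
\item[(i)] There is a rational lattice $\cL\subset\g^*$ which meets every orbit $O$ with $\cH_O\ne 0$.
\item[(ii)] Every rational $\ell\in\g^*$ has a positive integer multiple whose orbit $O$ satisfies $\cH_O\ne 0$.
\item[(iii)] Let $|O|=1+\min\{\|\ell\|:\ell\in O\cap\cL\}$. For every $J$ there is $k$ such that $|O|^J\|f\|_J\ll_J\|f\|_k$ for all $O$ and all smooth $f\in\cH_O$.
\end{enumerate}
\end{Lemma}

\begin{proof}
There are lattices $\Lambda_1\subset\Lambda\subset\Lambda_2$ in $G$ whose logarithms are additive lattices in $\g$ \cite[\S5.4]{CG}. Let $\cL_i$ be the lattice dual to $\log\Lambda_i$, and $F_i$ a bounded fundamental domain for $G/\Lambda_i$. For a Schwartz function $\phi$ on $G$, let $\hat\phi$ be the Fourier transform of $\phi\circ\exp$. By Poisson summation, the trace of $\phi$ on $L^2(G/\Lambda_i)$ equals
$$
\int_{F_i}\sum_{\lambda\in\Lambda_i}\phi(g\lambda g^{-1})\,dg
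=c_i\int_{F_i}\sum_{\ell\in\cL_i}\hat\phi(\Ad^*(g)\ell)\,dg
$$
with $c_i>0$. By Kirillov's character formula, $\tr\pi_O(\phi)=\int\hat\phi\,d\nu_O$ for a positive invariant measure $\nu_O$ on $O$. This gives two expressions for the same positive measure on $\g^*$. Restricting them to an orbit $O$, we find that the multiplicity $m_i(O)$ of $\pi_O$ in $L^2(G/\Lambda_i)$ satisfies
\begin{equation}\label{eq:trace}
m_i(O)\,\nu_O=c_i\int_{F_i}\sum_{\ell\in O\cap\cL_i}\delta_{\Ad^*(g)\ell}\,dg.
\end{equation}
Since $L^2(G/\Lambda_2)\subset L^2(X)\subset L^2(G/\Lambda_1)$, this proves (i) with $\cL=\cL_1$, and (ii).

Let $\cH_O\ne 0$, let $\psi$ be a smooth function supported in a fixed compact subset of $G$, and let $\phi=\psi^**\psi$. By \eqref{eq:trace},
$$
\|\pi_O(\psi)\|^2\le\tr\pi_O(\phi)\ll\|\psi\|^2_{C^{d+3}}\sum_{\ell\in O\cap\cL}(1+\|\ell\|)^{-d-3}\ll|O|^{-2}\|\psi\|^2_{C^{d+3}}.
$$
By approximation, the resulting bound holds for $\psi$ with $d+3$ continuous derivatives. A parametrix for a high power $\Delta^j$ of $\Delta=\sum_ie_i^2$ provides two such functions $\psi_1,\psi_2$ with $f=\pi_O(\psi_1)\Delta^jf+\pi_O(\psi_2)f$ for all smooth $f\in\cH_O$. Hence $|O|\,\|f\|\ll\|f\|_{2j}$. Applying this repeatedly to the derivatives of $f$, we obtain (iii).
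\end{proof}

The next lemma shows that only orbits of neutral functionals can keep a small height for a long time.

\begin{Lemma}\label{l:neutral}
There is $\epsilon>0$ with the following property. Let $n+2\le Q\le e^{\epsilon n}$, and let $\ell,\ell'\in\g^*$ be rational functionals of height at most $Q$ such that $\ell$ and $\ell'\circ D\alpha^n$ lie in the same coadjoint orbit. Then this orbit contains a neutral rational functional of height at most $Q^{O(1)}$.
\end{Lemma}

\begin{proof}
We refine the lower central series to a chain $0=\fa_0\subset\cdots\subset\fa_k=\g$ of rational $D\alpha$-invariant ideals whose successive quotients are irreducible over $\Q$. Then $[\g,\fa_j]\subset\fa_{j-1}$, and $D\alpha=\alpha_s$ on $\fa_j/\fa_{j-1}$. We show by induction on $j$ that $\ell$ and $\ell'$ can be moved within their orbits to rational functionals of height at most $Q^{O(1)}$ such that
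\begin{equation}\label{eq:agree}
\ell'|_{\fa_j}\hbox{ is neutral}\quad\hbox{and}\quad\ell=\ell'\circ D\alpha^n\hbox{ on }\fa_j.
\end{equation}
The case $j=k$ proves the lemma. Suppose that \eqref{eq:agree} holds for $j-1$.

For $\xi\in\g^*$, the stabiliser of $\xi|_{\fa_{j-1}}$ in $G$ is the connected group with Lie algebra $\mathfrak s(\xi)=\{S:\xi([S,\fa_{j-1}])=0\}$. For $S\in\mathfrak s(\xi)$,
$$
\xi\circ e^{\ad S}=\xi+\xi([S,\cdot])\quad\hbox{on $\fa_j$.}
$$
Thus the stabiliser moves $\xi|_{\fa_j}$ along the subspace
$$
\cT(\xi)=\{\xi([S,\cdot])|_{\fa_j}:S\in\mathfrak s(\xi)\}\subset(\fa_j/\fa_{j-1})^*,
$$
which depends only on $\xi|_{\fa_{j-1}}$. By the inductive hypothesis, $\cT(\ell')$ is rational and $\alpha_s$-invariant, and $\cT(\ell)=\cT(\ell')\circ D\alpha^n$. So these two spaces are both zero or both equal to $(\fa_j/\fa_{j-1})^*$.

Let $v$ be the component of $\ell'|_{\fa_j}$ in the sum of the generalised eigenspaces with eigenvalues different from $1$. It is rational, has height at most $Q^{O(1)}$, and vanishes on $\fa_{j-1}$.

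If $\cT(\ell)=0$, then $\ell=\ell'\circ D\alpha^n$ already holds on $\fa_j$, and therefore $\|v\circ D\alpha^n\|\le Q^{O(1)}$. Suppose that $v\ne 0$. We clear its denominators and apply Lemma \ref{l:dioph} to the above sum of eigenspaces, which carries an invariant lattice. As no eigenvalue there is a root of unity, we get $e^{cn}\le Q^{O(1)}$ with some $c=c(\alpha)>0$. This is impossible for small $\epsilon$. Hence $v=0$, and \eqref{eq:agree} holds.

In the other case, the linear system $\ell'([S,\cdot])|_{\fa_j}=-v$ is solvable. By Cramer's rule it has a rational solution $S$ of height at most $Q^{O(1)}$. We replace $\ell'$ by $\ell'\circ e^{\ad S}$, which is neutral on $\fa_j$. Since $D\alpha$ acts unipotently on neutral functionals and $n\le Q$, the restriction of $\ell'\circ D\alpha^n$ to $\fa_j$ now has height at most $Q^{O(1)}$. We move $\ell$ in the same way to make it agree with this restriction.
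\end{proof}

\subsection{Representations attached to neutral functionals}
We follow Kirillov's inductive construction, keeping track of the grading and of heights.

\begin{Lemma}\label{l:model}
Let $\ell\in\g^*$ be a neutral rational functional of height at most $Q$, where $Q\ge 2$. Then $\pi_\ell$ can be realised on $L^2(\R^k)$ so that
\begin{enumerate}
\item[(i)] there are real numbers $\chi_1,\ldots,\chi_k$ with $\sum_i|\chi_i|=h(\ell)$ for which the unitary operator
$$
\cD F(x)=e^{-(\chi_1+\cdots+\chi_k)/2}F(e^{-\chi_1}x_1,\ldots,e^{-\chi_k}x_k)
$$
satisfies $\cD\pi_\ell(g)\cD^{-1}=\pi_\ell(a(g))$ for $g\in G$,
\item[(ii)] $\g$ acts by differential operators with polynomial coefficients, and each of the operators $x_i$, $\partial/\partial x_i$ is a noncommutative polynomial in $e_1,\ldots,e_d$ of degree $O(1)$ with complex coefficients bounded by $Q^{O(1)}$.
\end{enumerate}
In particular, the smooth vectors are the Schwartz functions.
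\end{Lemma}

\begin{proof}
We call a basis $Z_1,\ldots,Z_p$ of a subalgebra $\h\subset\g$ {\em good} if each $Z_j$ lies in some $\g_\chi$, is defined over $\mathbb K$, has height at most $Q^{O(1)}$, and satisfies $[\h,Z_j]\subset\h_{j-1}$, where $\h_j=\langle Z_1,\ldots,Z_j\rangle$. Refining the lower central series, we get a good basis of $\g$. We prove the lemma for the restriction of $\ell$ to any subalgebra $\h$ with a good basis, by induction on $\dim\h$. Let $\mathfrak r$ be the radical of the form $\ell([\cdot,\cdot])$ on $\h$. If $\mathfrak r=\h$, the representation is an $a$-invariant character, and we take $k=0$.

Otherwise, let $Y=Z_j$ be the first basis vector outside $\mathfrak r$, and let $W$ be the first basis vector with $c:=\ell([W,Y])\ne 0$. If $W\in\g_\chi$, then $Y\in\g_{-\chi}$ because $\ell$ is neutral. Since $[\h,Y]\subset\mathfrak r$, the Jacobi identity shows that
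$$
\h'=\{Z\in\h:\ell([Z,Y])=0\}
$$
contains $[\h,\h]$. So $\h'$ is an ideal of codimension one. The vectors $Z_i-c^{-1}\ell([Z_i,Y])W$ with $Z_i\ne W$ form a good basis of it. The radical of the form on $\h'$ is $\mathfrak r\oplus\R Y$. Hence $h$ decreases by $|\chi|$ when we pass from $\h$ to $\h'$, and a polarisation for $\ell|_{\h'}$ is also one for $\ell|_\h$. It follows that the representation $\pi$ attached to $\ell|_\h$ is induced from the representation $\pi'$ attached to $\ell|_{\h'}$. It acts on functions $F$ from $\R$ to the space of $\pi'$ by
$$
d\pi(W)=-\frac{d}{dx},\qquad(d\pi(Z)F)(x)=d\pi'(e^{-x\ad W}Z)F(x)\quad(Z\in\h').
$$
If $\cD'$ is the operator constructed for $\pi'$, then $\cD F(x)=e^{-\chi/2}\cD'(F(e^{-\chi}x))$ satisfies (i).

The ideal $\h_j$ lies in $\mathfrak r\oplus\R Y$, so it acts in $\pi'$ by the scalars $2\pi i\ell$. Therefore $d\pi(Y)$ is multiplication by $2\pi i(\ell(Y)-cx)$. Since $|c|\ge Q^{-O(1)}$, the operators $x$ and $d/dx$ have the form required in (ii). For $Z\in\h'$, the fibrewise action of $d\pi'(Z)$ is given by the finite sum
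$$
\sum_{i\ge 0}\frac{x^i}{i!}\,d\pi((\ad W)^iZ).
$$
Substituting this in the polynomials provided by the inductive hypothesis, we obtain (ii) for the remaining variables.
\end{proof}

\begin{Corollary}\label{c:decay}
Let $O$ be the orbit of a functional $\ell$ as in Lemma \ref{l:model}, and let $f,g\in C^\infty(X)$ be such that $f$ and $g\circ\alpha^n$ belong to $\cH_O$, where $n\ge 1$. Then
$$
|\langle f,g\circ\alpha^n\rangle|\le(nQ)^{O(1)}e^{-h(\ell)n/2}\|f\|_{J}\|g\|_{J}\quad\hbox{with $J=O(1)$.}
$$
\end{Corollary}

\begin{proof}
We realise $\cH_O$ as a space of vector-valued functions on $\R^k$. By Lemma \ref{l:model}(ii) and the Sobolev embedding theorem, there is $J=O(1)$ such that every smooth $F\in\cH_O$ satisfies
$$
|F(x)|\le Q^{O(1)}\|F\|_J\prod_{i=1}^k(1+x_i^2)^{-1}.
$$
Since
$$
\int_\R\frac{e^{-n\chi/2}\,dx}{(1+e^{-2n\chi}x^2)(1+x^2)}\le\pi e^{-n|\chi|/2},
$$
we get $|\langle\cD^nf,F\rangle|\le Q^{O(1)}e^{-h(\ell)n/2}\|f\|_J\|F\|_J$. We apply this to $F=\cD^n(g\circ\alpha^n)$. By Lemma \ref{l:model}(i) and \eqref{eq:chain},
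\begin{equation}\label{eq:intertwine}
ZF=\cD^n\big(((D\alpha^na^{-n}Z)g)\circ\alpha^n\big)\quad\hbox{for $Z\in\g$,}
\end{equation}
so $\|F\|_J\ll n^{dJ}\|g\|_J$ by \eqref{eq:poly}.
\end{proof}

\subsection{Proof of Theorem \ref{th:smooth}}
Let $\eta=h_*(\alpha)/2$ in case (i), and let $\eta>0$ be arbitrary in case (ii). We take smooth $f$ and $g$ with zero integrals and denote their components in $\cH_O$ by $f_O$ and $g_O$. Then
$$
\langle f,g\circ\alpha^n\rangle=\sum_{O\ne\{0\}}\langle f_O,g_{O'}\circ\alpha^n\rangle,
\qquad O'=O\circ D\alpha^{-n}.
$$
By Lemma \ref{l:spectrum}(i), the orbits $O$ and $O'$ in a nonzero term contain rational functionals of height at most $Q=C(n+2)|O|\,|O'|$, where $C\ge 1$ is a constant. We claim that for some $J=J(\eta)$,
\begin{equation}\label{eq:term}
|\langle f_O,g_{O'}\circ\alpha^n\rangle|\le Q^Je^{-\eta n}\|f_O\|_J\|g_{O'}\|_J.
\end{equation}
If $Q>e^{\epsilon n}$, this is trivial as soon as $J\ge\eta/\epsilon$. If $Q\le e^{\epsilon n}$, then by Lemma \ref{l:neutral} the orbit $O$ contains a nonzero neutral rational functional of height at most $Q^{O(1)}$. This cannot happen in case (ii). In case (i), the claim follows from Corollary \ref{c:decay} and \eqref{eq:hmin}.

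We sum \eqref{eq:term} over $O$ using Lemma \ref{l:spectrum}(iii) and the Cauchy--Schwarz inequality. This gives
$$
|\langle f,g\circ\alpha^n\rangle|\ll n^Je^{-\eta n}\|f\|_k\|g\|_k
$$
for some $k=k(\eta)$. By density the estimate extends to the Sobolev space of order $k$, and so $\cC_\theta(\alpha^n)\ll n^Je^{-\eta n}$ for $\theta\ge k$. This proves (ii) and the upper bound in (i).

For the lower bound, we take a nonzero periodic rational $\ell$ with $h(\ell)=h_*(\alpha)$. It is neutral, and by Lemma \ref{l:spectrum}(ii) we may assume that $\pi_\ell$ occurs in $L^2(X)$. Let $f\in C^\infty(X)$ correspond to the normalised Gaussian in the model of Lemma \ref{l:model}, and let $g_n=(\cD^{-n}f)\circ\alpha^{-n}$. These functions have zero integrals, and
$$
\langle f,g_n\circ\alpha^n\rangle=\langle\cD^nf,f\rangle=\prod_i\cosh(n\chi_i)^{-1/2}\ge e^{-h_*(\alpha)n/2}.
$$
By \eqref{eq:intertwine} and \eqref{eq:poly}, $\|g_n\|_j\ll_j n^{dj}$ for every $j$. So $\|g_n\|_{C^\theta}$ grows at most polynomially, by the Sobolev embedding theorem. This proves the lower bound for every $\theta>0$. \qed

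\section{The threshold $1/2$}\label{sec:threshold}

Here we compute $\gamma(\theta)$ for all $\theta$ in a family of two-step examples and deduce Theorem \ref{th:threshold}.

Let $\cQ$ be a rational subspace of the space of real symmetric $q\times q$ matrices, and $\cQ_\Z$ the lattice of integer matrices in it. We define a Lie algebra $\g=(\R^2\otimes\R^q)\oplus\cQ^*$, in which $\cQ^*$ is central, by
$$
[u\otimes x,u'\otimes x'](S)=\det(u,u')\,{}^txSx',\qquad S\in\cQ.
$$
The set $\Lambda=\exp\big((\Z^2\otimes\Z^q)\oplus\frac12\cQ_\Z^*\big)$ is a lattice in $G$. Let $\alpha$ act by $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ on $\R^2$, and trivially on $\R^q$ and $\cQ^*$. This is an ergodic automorphism of $X=G/\Lambda$ with $m(\alpha)=\chi_0$.

\begin{Proposition}\label{p:example}
Let $k$ be the least rank of a nonzero rational matrix in $\cQ$, with $k=\infty$ if $\cQ=0$. Then $\gamma(\theta)=\min\{\theta,k/2\}\chi_0$ for every $\theta>0$.
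\end{Proposition}

\begin{proof}
The periodic rational functionals on $\g$ are the rational matrices $S\in\cQ$, and $h(S)=\chi_0\rk(S)$. So $\gamma(\theta)\le\min\{\theta,k/2\}\chi_0$ by Theorems \ref{th:main} and \ref{th:smooth}.

For the opposite inequality, in the case $\cQ=0$ we let $k$ be any integer larger than $2\theta$. We put $\|f\|_{(A)}^2=\sum_{j\le 2k}A^{-2j}\|f\|_j^2$. We claim that for $A,B\ge 1$ and smooth $f,g$ with zero integrals,
\begin{equation}\label{eq:rank}
|\langle f,g\circ\alpha^n\rangle|\ll(ABe^{-\chi_0n})^{k/2}\|f\|_{(A)}\|g\|_{(B)}.
\end{equation}
Given this, \eqref{eq:sum} holds with $\kappa=k/2$ and $M=e^{\chi_0n}$, and it yields $\cC_\theta(\alpha^n)\ll n^2e^{-\min\{\theta,k/2\}\chi_0n}$, as required.

The space $L^2(X)$ is the orthogonal sum of the subspaces on which $z\in\cQ^*$ acts as $2\pi i\,z(S)$, where $S\in 2\cQ_\Z$. They are invariant under $G$ and $\alpha$, so it suffices to prove \eqref{eq:rank} on each of them with a uniform constant. For $S=0$ the functions live on the torus, and \eqref{eq:rank} follows from Parseval's identity and Lemma \ref{l:dioph}.

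For $S\ne 0$, we choose a nonzero $k\times k$ minor of $S$. Its absolute value is at least one. Let $x_1,\ldots,x_k$ and $x_1',\ldots,x_k'$ be the coordinate vectors in $\R^q$ corresponding to its rows and columns, and let $u_\pm\in\R^2$ be eigenvectors with eigenvalues $e^{\pm\chi_0}$. We set
$$
U_i=A^{-1}u_+\otimes x_i,\qquad V_j=B^{-1}e^{\chi_0n}u_-\otimes x_j'.
$$
The $U_i$ commute with each other, as do the $V_j$. The commutator $[U_i,V_j]$ acts as a scalar $\sqrt{-1}\,c_{ij}$, and $|\det(c_{ij})|\gg(e^{\chi_0n}/AB)^k$. By the Stone--von Neumann theorem, our subspace is a multiple of $L^2(\R^k)$, with $U_i=\partial/\partial y_i$ and $V_j=\sqrt{-1}\sum_ic_{ij}y_i$. Let
$$
\Delta_U=\Big(1-\sum_iU_i^2\Big)^k\quad\hbox{and}\quad\Delta_V=\Big(1-\sum_jV_j^2\Big)^k.
$$
On $L^2(\R^k)$, the operator $\Delta_U^{-1}\Delta_V^{-1}$ is the product of a Fourier multiplier and a multiplication operator, both given by square-integrable functions. Its Hilbert--Schmidt norm is a constant times $|\det(c_{ij})|^{-1/2}$. Hence,
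$$
|\langle f,g\circ\alpha^n\rangle|\ll(ABe^{-\chi_0n})^{k/2}\|\Delta_Uf\|\,\|\Delta_V(g\circ\alpha^n)\|,
$$
and \eqref{eq:rank} follows from \eqref{eq:chain}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:threshold}]
We first pass to homogeneous equations by a known device (cf.\ \cite[Ch.~7]{Mat}). Introducing new variables for monomials, we replace $P=0$ by a system of equations of degree at most two in $x_1,\ldots,x_{p'}$. We turn them into quadratic forms with a further variable $x_0$ and add the equations
$$
y^2-2z^2=x_0^2,\qquad z^2=x_1^2+\cdots+x_{p'}^2+w_1^2+w_2^2+w_3^2+w_4^2.
$$
In a rational solution with $x_0=0$, we have $y=z=0$, and then all the variables vanish. So a nonzero rational solution gives a rational zero of $P$. Conversely, a rational zero of $P$ extends to a solution with $x_0=1$. Indeed, the Pell equation has solutions with $z$ arbitrarily large, and every positive rational number is a sum of four rational squares.

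Let $B_1,\ldots,B_t$ be the symmetric $q\times q$ matrices of the resulting quadratic forms, and let
$$
\cQ=\{S:\tr(B_jS)=0\hbox{ for }j=1,\ldots,t\}.
$$
A rational symmetric matrix of rank one is a multiple of $x\,{}^tx$ with $x\in\Q^q\setminus\{0\}$, and $\tr(B_jx\,{}^tx)={}^txB_jx$. Hence $k=1$ if and only if $P$ has a rational zero. The theorem now follows from Proposition \ref{p:example}.
\end{proof}

\begin{Remark}
{\em
Let $q=2$, and let $\cQ$ be defined as above by the single form $x^2-y^2$, or by the single form $x^2-2y^2$. These forms are equivalent over $\R$. We obtain one automorphism of one Lie group and two invariant lattices, for which the mixing exponents of Lipschitz functions are $\chi_0/2$ and $\chi_0$ respectively.
}
\end{Remark}

\end{document}
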